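\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ck}{\mathcal K}
\newcommand{\ball}{\mathfrak B}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\db}{\bar\delta}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\vph}{\varphi}
\newcommand{\vth}{\vartheta}
\newcommand{\grad}{\nabla}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}

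\title{\bf Bi-Lipschitz mollification by Ricci flow,\\
and the Lipschitz structure of Ricci limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simon and Topping used Ricci flow to smooth a noncollapsed three-dimensional
ball with a lower Ricci bound, changing its distance function by a bi-H\"older
amount. We show that the H\"older loss can be removed by a diffeomorphism: the
smoothed metric is uniformly bi-Lipschitz to the original one. The logarithm of
the distortion is bounded linearly by the volume deficit, which is the optimal
order.

It follows that a noncollapsed three-dimensional Ricci limit space has
bi-Lipschitz charts at every point, singular or not, with constants that can be
taken close to one at regular points. We also obtain a Lipschitz stability
theorem, and show that a complete three-manifold with nonnegative Ricci
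curvature and Euclidean volume growth is bi-Lipschitz to $\R^3$. Corresponding
results hold in all higher dimensions under a PIC1 lower bound.
\end{abstract}

\tableofcontents

\section{Introduction}

Ricci flow can be used to replace a metric about which little is known by one
of bounded geometry. How much this tells us about the original metric depends
on how closely the two can be compared. Building on work of Hochard
\cite{Hochard}, Simon and Topping \cite[Theorem 1.1]{ST} constructed such a flow
on any noncollapsed three-dimensional ball with a lower Ricci bound. They
showed that the identity map between the initial and the evolved metrics is
Lipschitz in one direction and H\"older in the other. For the identity map this
cannot be improved, as the solitons emerging from cones show
\cite[Remark 3.2]{ST}. In this paper we show that a different map is Lipschitz
in both directions.

The size of the distortion is governed by the \emph{volume deficit}
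$$\vth(x,r):=\max\Big\{0,\ 1-\frac{\Vol B(x,r)}{\omega_n r^n}\Big\}\in[0,1],$$
where $\omega_n$ is the volume of the unit ball in $\R^n$. Along a Ricci flow,
$\vth$ always refers to the initial metric. On a limit space, volume means
$n$-dimensional Hausdorff measure.

\begin{thm}[Bi-Lipschitz mollification theorem]\label{moll}
Let $(M^3,g_0)$ be a Riemannian manifold, not necessarily complete, containing
a ball $B_{g_0}(x_0,1)\subset\subset M$ on which $\Ric_{g_0}\geq-\al_0$ and whose
volume is at least $v_0>0$. Given $\ep\in(0,1/10)$, there are constants
$T,\al,c_0,C>0$, depending only on $\al_0,v_0,\ep$, and a Ricci flow $g(t)$,
$t\in[0,T]$, on $\ball:=B_{g_0}(x_0,1-\ep)$ with $g(0)=g_0$ and
\begin{equation}\label{moll_curv}
\Ric_{g(t)}\geq-\al,\qquad |\Rm|_{g(t)}\leq c_0/t,
\end{equation}
that has the following property. For each $t\in(0,T]$ there is a compactly
supported diffeomorphism $\Phi$ of $\ball$, isotopic to the identity and moving
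points a $g_0$-distance of at most $C\sqrt t$, such that
\begin{equation}\label{moll_lip}
e^{-C(\vth(x,t^{1/4})+\sqrt t)}\,g_0\ \leq\ \Phi^*g(t)\ \leq\
e^{C(\vth(x,t^{1/4})+\sqrt t)}\,g_0
\end{equation}
at every $x\in B_{g_0}(x_0,1-2\ep)$. In particular
$L^{-2}g_0\leq\Phi^*g(t)\leq L^2g_0$ there, with $L=L(\al_0,v_0,\ep)$
independent of $t$.
\end{thm}

\begin{rmk}
The flow is that of \cite{ST}, and the new assertion is the existence of $\Phi$.
Being isometric to $g(t)$, the metric $\Phi^*g(t)$ inherits its bounds on Ricci
curvature, volume, and all derivatives of the curvature.
\end{rmk}

Our main application is to Ricci limit spaces. In three dimensions and without
collapse, these were shown to be locally bi-H\"older to smooth manifolds in
\cite{ST}, and McLeod and Topping \cite{MT} found a single global homeomorphism
with this regularity.

\begin{thm}[Ricci limits in 3D are Lipschitz manifolds]\label{limit}
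Let $(X,d,y_\infty)$ be a pointed Gromov-Hausdorff limit of complete
three-manifolds $(M_i,g_i,y_i)$ with $\Ric_{g_i}\geq-\al_0$ and
$\Vol B_{g_i}(y_i,1)\geq v_0>0$. Let $x$ be any point of $X$. There are
$C,\rho_0>0$, depending only on $\al_0$, $v_0$ and an upper bound for
$d(x,y_\infty)$, such that for each $\rho\in(0,\rho_0]$ the ball
$(B(x,\rho^5),d)$ is $L$-bi-Lipschitz homeomorphic to an open subset of $\R^3$,
where
$$\log L\leq C(\vth(x,\rho)+\rho).$$
If $\theta(x)\in(0,1]$ is the volume density at $x$, then the infimum $L(x)$ of
the bi-Lipschitz constants of charts around $x$ satisfies
\begin{equation}\label{sharp}
\tfrac16(1-\theta(x))\leq\log L(x)\leq C(1-\theta(x)).
\end{equation}
Moreover, $X$ is homeomorphic to a smooth Riemannian manifold by a locally
bi-Lipschitz map.
\end{thm}

The lower bound in \eqref{sharp} is elementary. It shows that the charts cannot
be almost isometric at a singular point, and that the linear dependence on the
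deficit in \eqref{moll_lip} is optimal.

Cheeger and Colding constructed bi-H\"older charts near the regular set of a
noncollapsed Ricci limit space and asked whether they can be made bi-Lipschitz
\cite[Theorem 5.14, Remark 5.15]{CC97}. Examples of Colding and Naber \cite{CN}
show that harmonic coordinates and distance coordinates will not do. A recent
preprint of OpenAI \cite{OAI} constructs a bi-Lipschitz chart, with a
dimensional constant, at every \emph{regular} point of a noncollapsed RCD space
of any dimension. That argument works at scales where the space is almost
Euclidean. Theorem \ref{limit} covers all singular points as well, gives charts
of uniform size, and shows that $L(x)=1$ at regular points. For surfaces,
bi-Lipschitz parametrisations were obtained by Bonk and Lang \cite{BL}. For
almost Euclidean Alexandrov spaces, quantitative almost isometric charts are
given by Jiang and Li \cite{JL}.

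We record two global consequences.

\begin{cor}[Lipschitz finiteness and stability]\label{stab}
Given $\al_0,v_0,D>0$ there is $L<\infty$ such that the closed three-manifolds
with $\Ric\geq-\al_0$, volume at least $v_0$ and diameter at most $D$ are each
$L$-bi-Lipschitz diffeomorphic to a member of one finite list of Riemannian
manifolds. If a sequence $M_i$ of them converges to $X$ in the
Gromov-Hausdorff sense, then for large $i$ there are $L$-bi-Lipschitz
homeomorphisms $M_i\to X$ that are $o(1)$-Gromov-Hausdorff approximations.
\end{cor}

Under a lower bound on sectional curvature, a bi-Lipschitz form of Perelman's
stability theorem was claimed by Perelman but not published; see \cite{KLP}.

\begin{cor}[Euclidean volume growth]\label{evg}
Let $(M^3,g)$ be complete, with $\Ric\geq0$ and asymptotic volume ratio
$\theta\geq\theta_0>0$. Then $M$ is $L$-bi-Lipschitz homeomorphic to $\R^3$, with
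$\log L\leq C(\theta_0)(1-\theta)$.
\end{cor}

All of these results come from the following theorem, which holds in every
dimension. We write $\Ric_2\geq-\ka$ if the sectional curvatures satisfy
$K(e_1,e_2)+K(e_1,e_3)\geq-\ka$ for all orthonormal triples $e_1,e_2,e_3$. When
$n=3$ this says that $\Ric\geq-\ka$.

\begin{thm}[Distortion theorem]\label{main}
For $n\geq3$ and $c_0\geq1$ there are $\tau,C>0$ such that the following holds.
Let $(M^n,g(t))$, $t\in[0,T]$, be a smooth Ricci flow, not necessarily
complete, and let $\ck\subset M$ be compact. Suppose that for each $x\in\ck$ we
have $B_{g(0)}(x,10)\subset\subset M$, and that on this ball, for $t\in(0,T]$,
\begin{equation}\label{hyp}
\Ric_2\geq-1,\qquad|\Rm|\leq c_0/t,\qquad\inj\geq\sqrt{t/c_0}.
\end{equation}
Then for each $0<t\leq\min\{T,\tau\}$ there is a compactly supported
diffeomorphism $\Phi$ of $M$, isotopic to the identity and moving points a
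$g(0)$-distance of at most $C\sqrt t$, such that \eqref{moll_lip} holds with
$g_0=g(0)$ at every $x\in\ck$.
\end{thm}

A curvature tensor is \emph{weakly PIC1} if its product with a line has
nonnegative isotropic curvature. This implies $\Ric_2\geq0$, and it is implied by
nonnegative or 2-nonnegative curvature operator. Let $\mathrm I$ be the
curvature tensor of the unit sphere. Lai \cite{Lai} extended the local existence
theory of \cite{ST} and its bi-H\"older consequences to PIC1 lower bounds, using
estimates of Bamler, Cabezas-Rivas and Wilking \cite{BCW}. We can therefore
deduce the following.

\begin{thm}[Higher dimensions]\label{pic}
Let $n\geq4$, and replace each condition of the form $\Ric\geq-\al$ by the
condition that $\Rm+\al\mathrm I$ is weakly PIC1. Then Theorem \ref{moll},
Theorem \ref{limit} without its final sentence, and Corollaries \ref{stab} and
\ref{evg} hold in dimension $n$. The constants now depend also on $n$, and
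$\frac16$ becomes $\frac1{2n}$ in \eqref{sharp}.
\end{thm}

A lower Ricci bound alone is not enough for $n\geq4$, since $\R^4/\{\pm1\}$ is a
limit of rescaled Eguchi-Hanson metrics. We make no claim about RCD spaces that
are not limits of manifolds.

\medskip
\emph{Method.} The map $\Phi$ is obtained by integrating a vector field $X$
whose symmetrised derivative cancels the Ricci tensor, up to an error that is
integrable in time along every trajectory. For each point $x$, volume
comparison provides a quantity $\de(x,t)$, measuring how far the initial metric
is from a cone with vertex $x$ at scale $\sqrt t$, for which
$\int\de^2\,dt/t$ is bounded. There is no such bound for $\int\de\,dt/t$, so the
error has to be \emph{quadratic} in $\de$. In Section \ref{heat_sect} we show
that near $x$ the flow is within $O(\de)$ of an expanding soliton, however large
its curvature, and that the Ricci curvature is $O(\de^2)$ in the direction
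joining two such centres. In Section \ref{field_sect} we glue the radial fields
of the best local centres into one field $v$, and set
\begin{equation}\label{Xdef}
X=2\,\Ric(v)-\tfrac12\grad\big(\Ric(v,v)\big).
\end{equation}
With this choice all the errors that are linear in $\de$ cancel.

Several ingredients have antecedents. Lemma \ref{static} is a variant of the
Poisson regularisation of Cheeger and Colding \cite{CC96}, in the sharp form due
to Cheeger, Jiang and Naber \cite{CJN}. A two-centre estimate with squared
defects, on a static and almost Euclidean space, is central to \cite{OAI}, where
it feeds a quite different iteration of coordinate maps. Deruelle, Schulze and
Simon \cite{DSS} evolved distance functions by the heat equation along flows of
the present type. The tensor $g+2t\Ric$ was used to control the Lichnerowicz
heat equation by Deruelle and Lamm \cite{DL}, and weights for that equation go
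back to Anderson and Chow \cite{AC}. Flows of vector fields were used to build
bi-Lipschitz parametrisations of conformal metrics in \cite{BHS}.

\section{Curvature and cut-off lemmata}\label{prelim_sect}

In Sections \ref{prelim_sect} to \ref{main_sect} we assume the hypotheses of
Theorem \ref{main}. Positive constants $C,c,m$ depend only on $n$ and $c_0$, and
$C_k$ also on $k$. We assume $T\leq\tau$ and reduce $\tau$ finitely many times.
We write $d_t$ for the distance of $g(t)$, $B(x,r)$ for balls of $g(0)$, and
$\ck_s$ for the open $s$-neighbourhood of $\ck$ with respect to $g(0)$. For each
$x\in\ck_2$ we fix a smooth domain $\Omega_x$ with
$B(x,3)\subset\Omega_x\subset B(x,4)$.

The hypotheses give $\Ric\geq-(n-1)/2$. By Shi's estimates, the shrinking balls
lemma \cite[Lemma 2.2]{ST} and volume comparison, within $\ck_9$ we have
$$|\grad^k\Rm|\leq C_kt^{-1-k/2},\quad
B_{g(t)}(x,s)\subset B(x,s+C\sqrt t),\quad
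\Vol_{g(t)}B(x,s)\leq Cs^n .$$
Fix $r_0=r_0(n,c_0)\in(0,1/40)$ so small that where $d_t(y,z)\leq20r_0\sqrt t$
the function $d_t(y,z)^2$ is smooth, with scale-invariant bounds on all its
derivatives, and the \emph{radial field}
$$v_y:=\tfrac12\grad d_t(y,\cdot)^2$$
satisfies $|\grad v_y-I|\leq1/10$.

To \emph{rescale at time $t_1$} is to pass to the flow $t_1^{-1}g(t_1t)$,
$t\in[0,1]$. We then write $\ka:=t_1$ and $\La:=\ka^{-1/2}$, so that
$\Ric_2\geq-\ka$, $\Ric\geq-n\ka$, and former unit balls have radius $\La$. A term
bounded by $C\La^me^{-c\La}$ is at most $C\ka$, and is called \emph{negligible}.

We write $\Box=\partial_t-\Delta$, and $D_t$ for the time derivative in an
evolving orthonormal frame. For a symmetric 2-tensor $S$ let
$(\Rm\cdot S)_{ij}=R_{ikjl}S_{kl}$, so that $\Rm\cdot g=\Ric$. The Lichnerowicz
heat equation is
\begin{equation}\label{lich}
D_tS=\Delta S+2\,\Rm\cdot S .
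\end{equation}
It is solved by $\Ric$, and hence by $g+2t\Ric$. If $\Box q=0$, then $\grad^2q$
also solves it, and $D_t\grad q=\Delta\grad q$; see \cite[Chapter 2]{CLN}.

For weakly PIC1 tensors, part (ii) of the next lemma is due to Zhao and Zhu; see
\cite[Proposition 2.1]{CLL}.

\begin{lemma}\label{alg}
There is $a=a(n)$ such that if $\Ric_2\geq-\ka$ and $P:=R+a\ka$, then
\begin{itemize}
\item[(i)] $|\Rm|\leq CP$;
\item[(ii)] $2\langle\Rm\cdot S,S\rangle\leq P|S|^2$ for all symmetric $S$;
\item[(iii)] if $n\geq4$, then $W_{ij}:=R_{ikjl}Z_kZ_l$ satisfies
$|W|\leq C(|\Ric(Z,Z)|+\ka|Z|^2)$ for all vectors $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
By adding $\frac\ka2\mathrm I$ we may assume $\ka=0$. If $n\geq4$, then $W$ has at
least three eigenvalues on $Z^\perp$, and any two have nonnegative sum. So each
is at most $\tr W=\Ric(Z,Z)$ in modulus, which is (iii). Since
$0\leq\Ric\leq Rg$, this gives (i) for $n\geq4$. For $n=3$, (i) holds because
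$\Ric$ determines $\Rm$.

For (ii), diagonalise $S$, with eigenvalues $s_i$. Then
$$R|S|^2-2\langle\Rm\cdot S,S\rangle=2\sum_{i<j}K_{ij}c_{ij},\qquad
c_{ij}:=|S|^2-2s_is_j\geq0 .$$
If $K_{ij}<0$, then $K_{ik},K_{jk}\geq|K_{ij}|$ for all $k\neq i,j$. Thus the pairs
with negative curvature are disjoint, and any other pair meets at most two of
them, or at most one if $n=3$. It therefore suffices to check that
$\Sigma:=\sum_{k\neq i,j}(c_{ik}+c_{jk})$ is at least $2c_{ij}$ if $n\geq4$, and at
least $c_{ij}$ if $n=3$. Put $\xi=s_i+s_j$ and $\eta=\sum_{k\neq i,j}s_k$. If $n=3$
then $\Sigma-c_{ij}=(\xi-\eta)^2$. If $n\geq4$ then
$$\tfrac12\Sigma-c_{ij}=(n-3)|S|^2+2s_is_j-\xi\eta\geq\xi^2+\tfrac12\eta^2-\xi\eta\geq0.
\qedhere$$
\end{proof}

\begin{lemma}[Cut-off functions]\label{cutoff}
Let $y\in\ck_3$, and rescale at any time. There are functions as follows,
continuous for $t\in[0,1]$ and smooth for $t>0$.
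\begin{itemize}
\item[(i)] For fixed $0<s<s'\leq5$, a function $\psi$ with values in $[0,1]$, equal
to $1$ on $B(y,s\La)$ and supported in $B(y,s'\La)$, with $|\grad\psi|\leq C$ and
$(\partial_t\pm\Delta)\psi\leq C$.
\item[(ii)] A function $\vph\geq0$ supported in $B(y,\La)$, with
$\vph\leq Ce^{-d_0(y,\cdot)}$, with $\vph\geq c$ on $B_{g(1)}(y,4)$, and with
\begin{equation}\label{phi}
(\partial_t+\Delta)\vph\leq C\vph+Ce^{-\La/4},\qquad
|\grad\vph|^2\leq\vph\,(C\vph+Ce^{-\La/4}).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $\eta(z,t)$ be the average of $d_0(y,z')$ against the measure
$k(d_t(z,z')^2/t)\,dV_{g(t)}(z')$, where $k\geq0$ is a smooth bump function
supported in $[0,r_0^2]$ with $k(0)>0$. The oscillation of $d_0(y,\cdot)$ on the
support of this measure is at most $C\sqrt t$. Hence
$$|\eta-d_0(y,\cdot)|\leq C\sqrt t,\qquad|\grad\eta|\leq C,\qquad
|\partial_t\eta|+|\Delta\eta|\leq C/\sqrt t .$$
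After adding a multiple of $\sqrt t$ to $\eta$, we also have
$\partial_t\eta\geq|\Delta\eta|$. Every smooth nonincreasing $\chi$ then satisfies
$(\partial_t\pm\Delta)\chi(\eta)\leq C|\chi''(\eta)|$. For $\psi$, take a
nonincreasing cut-off of $\eta/\La$. For $\vph$, take $e^{-\eta}\chi_0(\eta/\La)^2$,
where $\chi_0$ decreases from $1$ on $(-\infty,\frac14]$ to $0$ on
$[\frac12,\infty)$.
\end{proof}

We use these functions in the identity
\begin{equation}\label{ibp}
\frac d{dt}\int\vph f\,dV=\int\vph\,(\Box-R)f\,dV+\int f\,(\partial_t+\Delta)\vph\,dV,
\end{equation}
and in the same identity for $\psi$. If $f\geq0$ and
$\int_0^1\!\int_{B(y,\La)}f\leq C\La^m$, then the terms $e^{-\La/4}$ in \eqref{phi}
make a negligible contribution after integration in time. Taking $f=1$ gives
\begin{equation}\label{Pint}
\int_0^1\!\!\int_{B(y,4\La)}P\leq C\La^n,\qquad\int_0^1\!\!\int\vph P\leq C .
\end{equation}

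The coefficient $\Rm$ in \eqref{lich} is only bounded by $c_0/t$, which is not
integrable. The next lemma gives an energy inequality in spite of this.

\begin{lemma}[Weighted energy inequality]\label{energy}
Let $x\in\ck_2$, and rescale at any time. There is a function $\zeta$ with
$c\leq\zeta\leq C$ on $B(x,\La)\times[0,1]$ such that every solution $S$ of
\eqref{lich} there satisfies
$$(\Box-R)(\zeta|S|^2)\leq a\ka\,\zeta|S|^2-c\big(|\grad S|^2+P|S|^2\big).$$
\end{lemma}

\begin{proof}
Solve $\Box u=Pu$ on $\Omega_x$ with $u=1$ on the parabolic boundary. This problem
is invariant under rescaling, and $u\geq1$ because $P\geq0$.

We claim that $u\leq C_*(n,c_0)$ at each point $y$ of the original ball $B(x,1)$,
at any time. Rescale at that time. The function $f=u-1\geq0$ vanishes on the
parabolic boundary and satisfies $(\Box-R)f=a\ka f+P$. Integrating over $\Omega_x$,
where the boundary term has a good sign, and using \eqref{Pint}, we get
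$\int_{\Omega_x}f\leq C\La^n$. Now \eqref{ibp}, with $\vph$ centred at $y$, together
with \eqref{Pint} and Gronwall's inequality, gives $\int\vph f\leq C$ for
$t\in[0,1]$. The geometry is bounded for $t\in[\frac14,1]$, so the interior
parabolic estimate gives $u(y,1)\leq C_*$.

Choose $p\in(0,1)$ with $pC_*/(C_*-\frac12)>1$. Put $\zeta=(u-\frac12)^{-p}$ and
$b=|\grad u|/(u-\frac12)$. By Lemma \ref{alg}(ii),
\begin{align*}
\zeta^{-1}\Box(\zeta|S|^2)
&\leq-2|\grad S|^2+4pb|S||\grad S|-p(p+1)b^2|S|^2
+\Big(2-\frac{pu}{u-\frac12}\Big)P|S|^2\\
&\leq-\frac{2(1-p)}{1+p}|\grad S|^2+(1-c)P|S|^2 .
\end{align*}
Subtracting $R|S|^2=(P-a\ka)|S|^2$ gives the result.
\end{proof}

\section{The volume defect and regularised distance}\label{static_sect}

This section concerns only the initial metric. Let $x\in\ck_2$, $r=d_0(x,\cdot)$
and $q_0=r^2/2$. By Laplacian comparison,
$$\mu:=n(1+r^2)\,dV-\Delta q_0$$
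is a nonnegative measure on $B(x,5)$. Define
$$\de(x,t)^2:=t+t\int_{\sqrt t}^5\frac{\mu(B(x,s))}{s^{n+3}}\,ds,\qquad
\db(x,t):=\de(x,t)+\frac1{\sqrt t}\int_0^t\frac{\de(x,s)}{\sqrt s}\,ds .$$
Since $\mu(B(x,s))$ increases with $s$, each of $\de$ and $\db$ changes by at most a
bounded factor when $t$ changes by a factor of at most $4$.

\begin{lemma}[Square summability]\label{dini}
We have $\sqrt t\leq\de\leq\db\leq C$, and for $t_1\leq\tau$,
$$\int_0^{t_1}\db(x,t)^2\,\frac{dt}t\leq C\big(\vth(x,t_1^{1/4})+\sqrt{t_1}\big).$$
\end{lemma}

\begin{proof}
Let $V(s)=\Vol B(x,s)$ and $D(s)=s^{-n}\mu(B(x,s))$. For almost every $s$, the
measure $\Delta q_0$ gives mass $sV'(s)$ to $B(x,s)$. Thus
$D(s)/s=-(s^{-n}V)'+O(s)$, and
$$\int_0^\rho D(s)\frac{ds}s\leq\omega_n\vth(x,\rho)+C\rho^2\qquad(\rho\leq5).$$
This bounds $\de$, and hence $\db$. By Fubini's theorem,
$$\int_0^{t_1}\de^2\frac{dt}t=t_1+\int_0^5\min\Big\{1,\frac{t_1}{s^2}\Big\}D(s)\frac{ds}s .$$
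Splitting the last integral at $s=t_1^{1/4}$ gives the estimate for $\de$. In the
variable $\log t$, the function $\db-\de$ is the convolution of $\de$ with an
integrable kernel that involves only earlier times. Young's inequality then
gives the estimate for $\db$.
\end{proof}

Now rescale at time $t_1$ and write $\de=\de(x,t_1)$. Then
$\mu=n(1+\ka r^2)\,dV-\Delta q_0$. By the definition of $\de$ we have $\ka\leq\de^2$ and
$\mu(B(x,s))\leq C\de^2s^{n+2}$ for $1\leq s\leq4\La$. Hence, for fixed $m$,
\begin{equation}\label{mu}
\int_{B(x,4\La)}(1+r)^me^{-r/2}\,(d\mu+\ka\,dV)\leq C\de^2 .
\end{equation}

\begin{lemma}[Regularisation]\label{static}
There is a function $q_1$, continuous on $\overline{\Omega_x}$, locally
$C^{2,1/2}$ in $\Omega_x$ and equal to $q_0$ on $\partial\Omega_x$, such that
$|q_1|\leq C(1+r^2)$ on $\Omega_x$, $|\grad q_1|\leq C(1+r^2)$ on $B(x,\frac52\La)$, and
$$\int_{B(x,\frac32\La)}e^{-r}\Big(|q_1-q_0|^2+|\grad^2q_1-g|^2
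+|\Ric(\grad q_1,\grad q_1)|+\ka|\grad q_1|^2\Big)\leq C\de^2 .$$
\end{lemma}

\begin{proof}
Solve $\Delta q_1-q_1=n(1+\ka r^2)-q_0$ in $\Omega_x$ with boundary values $q_0$. The
right-hand side is Lipschitz, so $q_1\in W^{3,p}_{loc}$ for all $p<\infty$. The
difference $w=q_0-q_1$ satisfies $w-\Delta w=\mu$, so $w\geq0$. The maximum principle
also gives $q_1\geq-C$. Thus $w+|q_1|\leq C(1+r^2)$. Bochner's formula gives
$\Delta|\grad q_1|^2\geq-C(1+r^2)$, and the gradient bound follows from the
Caccioppoli and mean value inequalities on unit balls.

For a smooth function $f$ we have, as measures,
\begin{equation}\label{lapf}
\Delta f(q_0)=b(q_0)\,dV-f'(q_0)\,\mu,\qquad
b(s):=n(1+2\ka s)f'(s)+2sf''(s).
\end{equation}
First take $f(q_0)=\exp(-\frac12\sqrt{1+r^2})$, cut off between $r=2\La$ and
$r=\frac52\La$. On $B(x,2\La)$ we have $b\leq f/4$ and $|\grad f(q_0)|\leq f/2$, and
outside that ball all the integrals below are negligible. Test $w-\Delta w=\mu$
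against $f(q_0)$, and then against $f(q_0)w$. Using $w\leq C(1+r^2)$ and \eqref{mu},
we obtain
\begin{equation}\label{west}
\int_{B(x,2\La)}e^{-r/2}\big(w+w^2+|\grad w|^2\big)\leq C\de^2 .
\end{equation}

Next put $h:=\Delta q_1-n=n\ka r^2-w$ and
$$u:=|\grad q_1|^2-2q_1=-2\langle\grad q_0,\grad w\rangle+|\grad w|^2+2w .$$
Bochner's formula reads
$$|\grad^2q_1-g|^2+\Ric(\grad q_1,\grad q_1)
=\tfrac12\Delta u-h-\langle\grad q_1,\grad h\rangle .$$
We integrate this against $f(q_0)$, where now $f(q_0)=\exp(-\sqrt{1+r^2})$, cut off
between $r=\frac32\La$ and $r=2\La$. The terms in $h$ give
$\int h\,(\dv(f\grad q_1)-f)$, which is $O(\de^2)$ by \eqref{mu}, \eqref{west} and the
pointwise bounds. By \eqref{lapf} and the same estimates,
\begin{align*}
\int u\,\Delta f(q_0)&=-2\int b(q_0)\langle\grad q_0,\grad w\rangle+O(\de^2)\\
&=2\int w\,\big(b(q_0)\Delta q_0+b'(q_0)r^2\big)+O(\de^2)=O(\de^2).
\end{align*}
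Finally, $|\Ric(\grad q_1,\grad q_1)|\leq\Ric(\grad q_1,\grad q_1)+2n\ka|\grad q_1|^2$,
and the terms containing $\ka$ are controlled by \eqref{mu}.
\end{proof}

\section{Approximate solitons and the two-centre estimate}\label{heat_sect}

For $x\in\ck_2$, let $q^x$ solve $\Box q^x=0$ on $\Omega_x\times(0,T]$, with
$q^x=\frac12d_0(x,\cdot)^2$ on the parabolic boundary. Define
$$E^x:=\grad^2q^x-g-2t\Ric .$$
This tensor solves \eqref{lich}. Its vanishing would be the expanding soliton
equation.

\begin{prop}\label{twocentre}
Let $x,y\in\ck_2$, rescale at time $t_1$, and suppose that $d_1(x,y)\leq1$. Put
$Z=\grad(q^y-q^x)$. Then at time $1$, on $B_{g(1)}(x,1)$ and for all $k\geq0$,
\begin{align}
|\grad^kE^x|&\leq C_k\,\de(x,t_1),\label{Eest}\\
\big|\grad^k\big(\Ric(Z,Z)\big)\big|&\leq C_k\big(\de(x,t_1)+\de(y,t_1)\big)^2 .\label{Qest}
\end{align}
\end{prop}

\begin{proof}
Let $\tilde q^x$ solve the heat equation with the same lateral boundary values as
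$q^x$, but with the function $q_1$ of Lemma \ref{static} as initial data. Define
$\tilde E^x$ accordingly, and do the same for $y$. By Schauder theory, the first
two spatial derivatives of these functions are continuous down to $t=0$ in the
interior.

\smallskip
{\bf Step 1: Crude bounds.} The maximum principle gives
$|q^x|+|\tilde q^x|\leq C\La^2$. Since
$\Box|\grad\tilde q^x|^2=-2|\grad^2\tilde q^x|^2$, the function
$\psi^2|\grad\tilde q^x|^2+C(\tilde q^x)^2$ is a subsolution, for $\psi$ as in Lemma
\ref{cutoff}(i) and $C$ large. Hence $|\grad\tilde q^x|\leq C\La^2$ on
$B(x,\frac32\La)$. Applying \eqref{ibp} to $|\grad\tilde q^x|^2$ with a smaller
cut-off, and recalling \eqref{Pint}, we find
\begin{equation}\label{crude}
\int_0^1\!\!\int_{B(x,\frac54\La)}\Big(|\grad^2\tilde q^x|^2+P|\grad\tilde q^x|^2\Big)\leq C\La^m .
\end{equation}
These bounds make the cut-off errors below negligible.

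\smallskip
{\bf Step 2: Linear estimates.} Let $\vph$ be centred at $x$. Apply \eqref{ibp} to
$(q^x-\tilde q^x)^2$, which is a subsolution, and to $\zeta|\tilde E^x|^2$, using
Lemma \ref{energy}. Gronwall's inequality and Lemma \ref{static} give
$$\sup_{t\in[0,1]}\int\vph\big((q^x-\tilde q^x)^2+|\tilde E^x|^2\big)\leq C\de(x,t_1)^2 .$$
For $t\in[\frac14,1]$ the geometry is bounded, so interior parabolic estimates give
\begin{equation}\label{lin}
|\grad^k(q^x-\tilde q^x)|+|\grad^k\tilde E^x|\leq C_k\de(x,t_1)
\quad\text{on }B_{g(1)}(x,3)\times[\tfrac12,1].
\end{equation}
This proves \eqref{Eest}. The same bounds hold with $y$ in place of $x$.

\smallskip
{\bf Step 3: An equation with quadratic forcing.} Write
$\de=\de(x,t_1)+\de(y,t_1)$, and put
$$\tilde Z=\grad(\tilde q^y-\tilde q^x),\qquad H=\grad\tilde Z=\tilde E^y-\tilde E^x,
\qquad W_{ij}=R_{ikjl}\tilde Z_k\tilde Z_l .$$
The point of this step is that, by the Ricci identity, the tensor
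$(\Rm\,\tilde Z)_{ijk}:=R_{ijkl}\tilde Z_l$ is a linear expression in $\grad H$.

Recall Hamilton's equation
$$(D_t-\Delta)R_{ikjl}=2(B_{ikjl}-B_{iklj}+B_{ijkl}-B_{ilkj}),\qquad
B_{ijkl}=R_{piqj}R_{pkql}.$$
On contraction with $\tilde Z_k\tilde Z_l$, the third term gives $2\,\Rm\cdot W$, and
the other three are quadratic in $\Rm\,\tilde Z$. Since $(D_t-\Delta)\tilde Z=0$, the
remaining terms in $(D_t-\Delta)W$ are $-2R_{ikjl}H_{pk}H_{pl}$ and two terms of the
form $-2\grad_pR_{ikjl}H_{pk}\tilde Z_l$. We rewrite the latter using
$$\grad_pR_{ikjl}H_{pk}\tilde Z_l=\grad_p(R_{ikjl}\tilde Z_lH_{pk})
-R_{ikjl}H_{pl}H_{pk}-R_{ikjl}\tilde Z_l\grad_pH_{pk}.$$
With $*$ denoting universal contractions, we arrive at
\begin{equation}\label{Ueq}
(D_t-\Delta)U=\mathcal LU+\dv(H*\grad H)+\grad H*\grad H+\Rm*H*H,
\end{equation}
where $U=W$ and $\mathcal LU=2\,\Rm\cdot U$. We use this when $n\geq4$.

When $n=3$, the initial value of $W$ is not controlled by its trace, so we take
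$U=\tr W=\Ric(\tilde Z,\tilde Z)$ instead. Work in an eigenbasis of $\Ric$, let $K_i$
be the curvature of the plane orthogonal to $e_i$, and let $\{i,j,k\}=\{1,2,3\}$.
Then
$$2\langle W,\Ric\rangle-R\tr W=-4\sum_k\tilde Z_k^2K_iK_j
=|\Rm\,\tilde Z|^2-2|\Ric(\tilde Z)|^2 .$$
The right-hand side has the form $\grad H*\grad H$. So tracing the equation for $W$
shows that \eqref{Ueq} holds for this $U$, with $\mathcal LU=RU$.

In both cases $\langle\mathcal LU,U\rangle\leq P|U|^2$. Moreover, Lemma \ref{alg}(iii),
Lemma \ref{static}, the bound $d_0(x,y)\leq C$ and the triangle inequality for the
nonnegative form $\Ric+n\ka g$ give
\begin{equation}\label{init}
\int\vph\,(|U|+|H|^2)\leq C\de^2\qquad\text{at }t=0 .
\end{equation}

\smallskip
{\bf Step 4: The quadratic estimate.} Put $\mathcal E=|\grad H|^2+P|H|^2$. Consider
the triple $\mathbf U=(U,|H|^2,\ka)$, its norm $N=|\mathbf U|>0$, and
$\nu=\mathbf U/N$. By \eqref{Ueq}, \eqref{lich} and Lemma \ref{alg}(i),
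$$(D_t-\Delta)\mathbf U=(\mathcal LU,0,0)+\dv J+O(\mathcal E),\qquad|J|\leq C|H||\grad H| .$$
Therefore, with $J'=\langle\nu,J\rangle$,
\begin{align*}
\Box N&=\langle\nu,(D_t-\Delta)\mathbf U\rangle-N|\grad\nu|^2\\
&\leq PN+\dv J'+|\grad\nu||J|-N|\grad\nu|^2+C\mathcal E
\ \leq\ PN+\dv J'+C\mathcal E .
\end{align*}
In the last step we used $|J|^2/N\leq C|\grad H|^2$, which holds because
$N\geq|H|^2$.

The tensor $H$ solves \eqref{lich}. By Lemma \ref{energy}, for a large constant
$C_1$ the function $G=N+C_1\zeta|H|^2$ satisfies
$$(\Box-R)G\leq a\ka G+\dv J'-\mathcal E .$$
Insert this in \eqref{ibp}. By \eqref{phi},
$$\int\vph\dv J'\leq\int\vph|\grad H|^2+C\int_{B(x,\La)}(\vph+e^{-\La/4})|H|^2,$$
and the first term on the right is absorbed by $-\int\vph\mathcal E$. Gronwall's
inequality, \eqref{crude} and \eqref{init} now give $\int\vph|U|\leq C\de^2$ for all
$t\in[0,1]$.

By \eqref{lin}, the forcing terms in \eqref{Ueq} and all their spatial derivatives
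are $O(\de^2)$ on $B_{g(1)}(x,2)\times[\frac12,1]$. Interior estimates for the linear
system \eqref{Ueq} therefore improve the $L^1$ bound to $|\grad^kU|\leq C_k\de^2$ on
$B_{g(1)}(x,1)$ at time $1$. This is \eqref{Qest} for $\tilde Z$. Both $Z-\tilde Z$ and
$\Ric(\tilde Z)$ are $O(\de)$ in every $C^k$, by \eqref{lin} and the Ricci identity,
so \eqref{Qest} follows for $Z$.
\end{proof}

The point $x$ remains close to the centre of the approximate soliton.

\begin{lemma}\label{centre}
In the original scale, $|\grad q^x|(x,t)\leq C\sqrt t\,\db(x,t)$.
\end{lemma}

\begin{proof}
Write $q=q^x$ and $E=E^x$. We have $\dv\grad^2q=t\grad R+\dv E$ and
$\grad\Delta q=2t\grad R+\grad\tr E$, and the difference of these two expressions is
$\Ric(\grad q)$. Eliminating $\grad R$ gives
$$D_t\grad q=\dv\grad^2q=2\dv E-\grad\tr E-\Ric(\grad q).$$
By \eqref{Eest} and the lower Ricci bound, at the point $x$ we have
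$\frac d{dt}|\grad q|\leq n|\grad q|+C\de(x,t)/\sqrt t$ almost everywhere. The initial
data is smooth near $x$ and has a critical point there, so we may integrate from
$t=0$.
\end{proof}

\section{The correcting vector field}\label{field_sect}

In this section we rescale at a time $t_1$ and work with the single metric
$g=g(1)$. Distances and balls now refer to this metric, and $\db(x)$ means
$\db(x,t_1)$. We first show that two radial fields differ, to the accuracy we
need, by the almost parallel field $Z$.

\begin{lemma}\label{radial}
Let $x,y\in\ck_2$ with $d(x,y)\leq10r_0$. Put $\db=\db(x)+\db(y)$,
$Z=\grad(q^y-q^x)$ and $e=v_y-Z$. On $B_g(x,r_0)$, the tensors $\grad Z$ and
$\Rm\,Z$ are $O(\db)$ in every $C^k$. At each point $p$ of this ball,
\begin{align}
|e|+|\grad e-I|+|\grad^2e|&\leq C(\db+d(x,p)),\label{eest}\\
|e-v_x|&\leq C(\db+d(x,p)^2).\label{eest2}
\end{align}
\end{lemma}

\begin{proof}
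Since $\grad Z=E^y-E^x$, the first assertion follows from \eqref{Eest} and the Ricci
identity. It holds throughout $B_g(x,\frac12)$.

Let $\gamma:[0,1]\to M$ be the minimising geodesic from $y$ to $x$, and identify
tangent spaces along it by parallel transport. Put
$A=\int_0^1(g+2\Ric)_{\gamma(s)}\,ds$, so that $A\geq\frac12g$. Integrating $\grad^2q^y$
along $\gamma$, and applying Lemma \ref{centre} at both ends, we get
$Z(x)=A\gamma'+O(\db)$. As $\grad Z$ and $\Ric(Z)$ are $O(\db)$, we also have
$Z(x)=AZ(x)+O(\db)$. Hence
$$\gamma'=Z+O(\db)\quad\text{along }\gamma .$$
In particular $e(x)=O(\db)$, because $v_y(x)=\gamma'(1)$. It also follows that $\Rm$
and $\grad\Rm$ are $O(\db)$ whenever $\gamma'$ is inserted in one of the four
curvature slots.

Write $v=v_y$ and $S=\grad v-I$. Differentiating $\grad_vv=v$ gives
$$\grad_vS+S+S^2=-\Rm(\cdot,v)v .$$
Along $\gamma$ we have $v=s\gamma'$, so $\partial_s(sS)=-S^2+O(\db)$. Since
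$|S|\leq1/10$, this gives $S=O(\db)$ along $\gamma$. Now differentiate the equation
once more. Apart from $\grad_v\grad S+2\grad S$, each term contains either a factor
$S$, or a factor $\Rm$ or $\grad\Rm$ with $v$ in a curvature slot, and its other
factors are bounded. So $\partial_s(s^2\grad S)=O(s\db)$, and $\grad S=O(\db)$ along
$\gamma$.

This proves \eqref{eest} at $p=x$. It follows for all $p$ because the first three
derivatives of $e$ are bounded. Finally, $e-v_x$ is $O(\db)$ at $x$ and has
derivative $O(\db+d(x,\cdot))$, which gives \eqref{eest2}.
\end{proof}

\begin{prop}\label{field}
There is a smooth vector field $X$ on $\ck_{3/2}$, with $|X|+|\grad X|\leq C$, such
that for every $x\in\ck$ and every $p\in B_g(x,r_0)$ we have, at $p$,
\begin{align}
|\sym\grad X-\Ric|&\leq C\big(\db(x)^2+d(x,p)^2\big),\label{strain}\\
|X-\Ric(v_x)|&\leq C\big(\db(x)+d(x,p)^2\big).\label{value}
\end{align}
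\end{prop}

\begin{proof}
Take a maximal $r_0$-separated set $\{p_i\}$ in $\ck_{3/2}$. Take a partition of unity
$\{\chi_i\}$ on $\ck_{3/2}$, with $\chi_i$ supported in $B_g(p_i,2r_0)$ and with bounded
derivatives. These balls have bounded overlap. Choose $y_i\in B_g(p_i,3r_0)$ with
$$\db(y_i)\leq2\inf_{B_g(p_i,3r_0)}\db,$$
which is possible since $\db\geq\sqrt{t_1}$. Put $v=\sum_i\chi_iv_{y_i}$, and define $X$
by \eqref{Xdef}. The bounds on $X$ and $\grad X$ are immediate.

Fix $x$ and $p$, and write $\db=\db(x)$ and $\beta=\db+d(x,p)$. Only the indices with
$p\in\operatorname{supp}\chi_i$ matter at $p$. For these we have
$x\in B_g(p_i,3r_0)$, so
$$\db(y_i)\leq2\db,\qquad d(x,y_i)\leq6r_0 .$$
Let $Z_i=\grad(q^{y_i}-q^x)$ and $e_i=v_{y_i}-Z_i$, and decompose
$$v=e+Z,\qquad e=\sum_i\chi_ie_i,\qquad Z=\sum_i\chi_iZ_i .$$
Lemma \ref{radial} and the identity $\sum_id\chi_i=0$ give, at $p$,
\begin{equation}\label{eglued}
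|e|+|\grad e-I|+|\grad^2e|\leq C\beta,\qquad|e-v_x|\leq C(\db+d(x,p)^2).
\end{equation}
They also show that the one-form $Y=\Ric(Z,\cdot)$ and its first two derivatives are
$O(\db)$. Next apply \eqref{Qest} to $Z_i$, to $Z_j$ and to
$Z_i-Z_j=\grad(q^{y_i}-q^{y_j})$. By polarisation $\Ric(Z_i,Z_j)$ is $O(\db^2)$ in $C^2$,
and hence $\Ric(Z,Z)$ and its first two derivatives are $O(\db^2)$ at $p$.

Take a geodesic through $p$ with unit velocity $\xi$, and let a prime denote
covariant differentiation along it. Then
\begin{equation}\label{Xxi}
\langle X,\xi\rangle=2\Ric(e,\xi)-\tfrac12\big(\Ric(e,e)\big)'
+2Y(\xi)-\big(Y(e)\big)'-\tfrac12\big(\Ric(Z,Z)\big)' .
\end{equation}
At $p$ we have $e'=\xi+O(\beta)$, so \eqref{Xxi} equals
$\Ric(e,\xi)+O(\db+\beta^2)$. With \eqref{eglued}, this proves \eqref{value}.

To prove \eqref{strain}, differentiate \eqref{Xxi}. The last term contributes
$O(\db^2)$. The terms in $Y$ contribute
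$$-2Y'(e'-\xi)-Y''(e)-Y(e'')=O(\beta^2).$$
The first two terms contribute
$$\Ric(\xi,\xi)-\Ric(e'-\xi,e'-\xi)-2\Ric'(e'-\xi,e)-\Ric(e'',e)-\tfrac12\Ric''(e,e),$$
which is $\Ric(\xi,\xi)+O(\beta^2)$. Thus
$\langle\grad_\xi X,\xi\rangle=\Ric(\xi,\xi)+O(\beta^2)$ for every unit vector $\xi$.
\end{proof}

\section{Proof of the Distortion Theorem \ref{main}}\label{main_sect}

We return to the original scale, and denote by $t_1$ the time at which $\Phi$ is to
be constructed. As the flow is smooth and $\ck$ is compact, we can choose
$t_*\in(0,t_1)$ with
\begin{equation}\label{tstar}
e^{-t_1}g(0)\leq g(t_*)\leq e^{t_1}g(0)\qquad\text{on }\ck .
\end{equation}
No constant below depends on $t_*$.

For each $t\in[t_*,t_1]$, Proposition \ref{field} provides a vector field $X$ with
$\sqrt t|X|+t|\grad X|\leq C$ and the following property. If $x\in\ck$ and
$\varrho:=d_t(x,p)/\sqrt t\leq r_0/2$, then at $p$
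\begin{align}
t\,|\sym\grad X-\Ric|&\leq C(\db(x,t)^2+\varrho^2),\label{strain2}\\
\sqrt t\,|X-\Ric(v_x)|&\leq C(\db(x,t)+\varrho^2).\label{value2}
\end{align}
The left-hand sides are uniformly continuous in time, while $\db\geq\sqrt t$ and
$\db$ is comparable at nearby times. So the same field satisfies these estimates
at all sufficiently close times, after a fixed increase in $C$. The estimates are
convex in $X$. Using a partition of unity in time, we may therefore take $X$ to be
smooth on $\ck_{3/2}\times[t_*,t_1]$.

To keep trajectories close to their starting points, we truncate $X$. Let
$\sigma\in(0,r_0/10)$ be a constant to be chosen. Take a smooth
$\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$, and put
$$\hat X=hX,\qquad h=\chi(t|X|^2/\sigma^2).$$
Then $|\hat X|\leq2\sigma/\sqrt t$ and $t|\grad\hat X|\leq C$. Where
$\sqrt t|X|<\sigma$, the fields $\hat X$ and $X$ agree locally. Elsewhere,
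\eqref{value2} gives $\sigma\leq C(\db+\varrho)$. Hence $\hat X$ also satisfies
\eqref{strain2}, with a constant that depends on $\sigma$.

Multiply $\hat X$ by a fixed cut-off function that equals $1$ on $\ck_1$ and has
compact support in $\ck_{3/2}$. Let $\Phi_t$ be the flow of the resulting field, with
$\Phi_{t_*}=\mathrm{id}$, and put $\Phi=\Phi_{t_1}$. For any point $z$ that is moved,
$r(t)=d_t(z,\Phi_t(z))$ satisfies $r'\leq nr+2\sigma/\sqrt t$ almost everywhere. So
\begin{equation}\label{close}
d_t(z,\Phi_t(z))\leq5\sigma\sqrt t,
\end{equation}
and consequently $d_0(z,\Phi(z))\leq C\sqrt{t_1}$.

Now fix $x\in\ck$, and put $r(t)=d_t(x,\Phi_t(x))$, $\varrho=r/\sqrt t$ and
$\db=\db(x,t)$. By \eqref{close}, the estimates above apply at $p=\Phi_t(x)$.

\medskip
{\bf Claim:} If $\sigma$ and $\tau$ are small enough, then
$\displaystyle\int_{t_*}^{t_1}\varrho^2\,\frac{dt}t\leq C\int_0^{t_1}\db^2\,\frac{dt}t$.

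\smallskip
\emph{Proof of Claim:} Since $|\grad\Ric|\leq Ct^{-3/2}$, the evolution of the metric
contributes $-\Ric_p(v_x,v_x)+O(\varrho^3)$ to $\frac12(r^2)'$. By \eqref{value2}, the
motion of $p$ contributes
$$\langle\hat X,v_x\rangle=h\,\Ric_p(v_x,v_x)+O(\varrho\db+\varrho^3).$$
As $0\leq h\leq1$ and $\Ric\geq-n$, we find
$$t(\varrho^2)'=(r^2)'-\varrho^2\leq-\varrho^2+2nt\varrho^2+C\varrho\db+C\varrho^3,$$
with $C$ independent of $\sigma$. Because $\varrho\leq5\sigma$, we can now fix $\sigma$
and $\tau$ so that $t(\varrho^2)'\leq-\frac12\varrho^2+C\db^2$. Integrating against
$dt/t$, and using $\varrho(t_*)=0$, proves the claim.\hfill$//$

\medskip
Near $x$ we have $\partial_t(\Phi_t^*g(t))=2\Phi_t^*(\sym\grad\hat X-\Ric)$. So for any
nonzero $\xi\in T_xM$, estimate \eqref{strain2} for $\hat X$, the claim and Lemma
\ref{dini} give
$$\left|\log\frac{\Phi^*g(t_1)(\xi,\xi)}{g(t_*)(\xi,\xi)}\right|
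\leq C\int_{t_*}^{t_1}(\db^2+\varrho^2)\frac{dt}t
\leq C\big(\vth(x,t_1^{1/4})+\sqrt{t_1}\big).$$
Together with \eqref{tstar}, this is \eqref{moll_lip}.\hfill$\Box$

\section{Proof of the Mollification Theorem \ref{moll}}\label{moll_sect}

From here on we treat all $n\geq3$ together, so that Theorem \ref{pic} is proved at
the same time. For $n=3$, being weakly PIC1 means having $\Ric\geq0$. Constants may
now depend on the data in the statement being proved. We use two known results.

\smallskip
\emph{Local existence} (\cite[Theorem 1.6]{ST} for $n=3$, \cite[Theorem 1.1]{Lai} in
general). Suppose that $s_0>4$, that $B_{g_0}(x_0,s_0)\subset\subset M$, that
$\Rm+\mathrm I$ is weakly PIC1 on this ball, and that $\Vol B_{g_0}(x,1)\geq v_0>0$ for
all $x\in B_{g_0}(x_0,s_0-1)$. Then there is a Ricci flow on
$B_{g_0}(x_0,s_0-2)\times[0,T]$, starting at $g_0$, with $|\Rm|\leq c_0/t$ and with
$\Rm+\al\mathrm I$ weakly PIC1. Here $T,c_0,\al>0$ depend only on $n$ and $v_0$.

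\smallskip
\emph{Persistence of volume} (\cite[Lemma 2.3]{ST1}). Suppose that along a Ricci flow
the balls $B_{g(t)}(x,s)$ are relatively compact, that $\Ric\geq-\al$ and
$|\Rm|\leq c_0/t$ on them, and that $\Vol B_{g(0)}(x,s)\geq v_0>0$. Then
$\Vol B_{g(t)}(x,s)\geq v>0$ up to a time $T>0$, where $v$ and $T$ depend only on
$n,\al,c_0,v_0,s$.

\smallskip
In the setting of Theorem \ref{moll}, volume comparison gives a uniform lower volume
bound for balls of any fixed small radius centred in $B_{g_0}(x_0,1-\ep/4)$. Applying
local existence to a fixed rescaling of $g_0$, we obtain a flow with the required
curvature bounds on $B_{g_0}(x_0,1-\ep/2)$. After reducing $T$, the shrinking balls
lemma lets us apply persistence of volume, with $s=\ep/10$, at every point of
$\ball$. The Bishop-Gromov inequality and the injectivity radius estimate of
Cheeger, Gromov and Taylor \cite{CGT} then give
\begin{equation}\label{inj}
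\inj_{g(t)}\geq\sqrt{t/c_0}\qquad\text{on }\ball,
\end{equation}
after increasing $c_0$.

Multiply distances by a fixed $\lambda\geq20/\ep$, large enough that $\Ric_2\geq-1$ for
the rescaled flow. Theorem \ref{main} now applies with $\ck$ the closure of the
original ball $B_{g_0}(x_0,1-2\ep)$. It yields a diffeomorphism supported within
rescaled distance $\frac32$ of $\ck$, and hence in $\ball$. Scaling back gives
\eqref{moll_lip} with $\vth(x,\lambda^{-1/2}t^{1/4})$ in place of $\vth(x,t^{1/4})$. If
$T^{1/4}\leq\ep$, then the Bishop-Gromov inequality gives
$$\vth(x,\lambda^{-1/2}t^{1/4})\leq\vth(x,t^{1/4})+C\sqrt t,$$
which completes the proof.\hfill$\Box$

\section{Ricci limit spaces in 3D are Lipschitz manifolds}

We first construct charts on the smooth manifolds.

\begin{lemma}[Uniform charts]\label{chart}
Under the hypotheses of Theorem \ref{moll}, or of its analogue in Theorem \ref{pic},
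there are $C,\rho_0>0$, depending only on $n,\al_0,v_0$, such that the following holds
for $\rho\in(0,\rho_0]$. With $L=\exp(C(\vth(x_0,\rho)+\rho))$, there is an
$L$-bi-Lipschitz embedding $\Psi$ of the closed Euclidean ball of radius $\rho^4$ into
$(M,d_{g_0})$, with $\Psi(0)=x_0$, whose image contains $B_{g_0}(x_0,\rho^4/L)$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{moll} with $\ep=1/20$ and $t=\rho^4$. On the Euclidean ball of
radius $2t$, put
$$\Psi=\Phi^{-1}\circ\exp^{g(t)}_{\Phi(x_0)} .$$
By \eqref{inj} and $|\Rm|\leq c_0/t$, the exponential map here is an embedding that
distorts lengths by a factor of at most $1+Ct$. Every point $x$ in the image of $\Psi$
has $d_{g_0}(x,x_0)\leq C\rho^2$, so $\vth(x,\rho)\leq\vth(x_0,\rho)+C\rho$ by volume
comparison. By \eqref{moll_lip}, $\Psi$ distorts the lengths of curves by a factor of
at most $L$.

Let $|z|,|z'|\leq t$. The straight segment gives
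$d_{g_0}(\Psi(z),\Psi(z'))\leq L|z-z'|$. A curve from $\Psi(z)$ to $\Psi(z')$ has length
at least $|z-z'|/L$ if it stays in the image of $\Psi$, and at least
$2t/L\geq|z-z'|/L$ if it does not. Similarly, a curve that starts at $x_0$ and has
length less than $t/L$ stays in the image of the ball of radius $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
Choose $x_i\in M_i$ converging to $x$. Volume comparison bounds
$\Vol B_{g_i}(x_i,1)$ from below in terms of the permitted data, and volume
convergence \cite{CC97} gives $\vth(x_i,\rho)\to\vth(x,\rho)$. Apply Lemma \ref{chart}
at each $x_i$. By the Arzel\`a-Ascoli theorem, a subsequence of the maps converges to
an $L$-bi-Lipschitz embedding $\Psi$ into $X$, with $L=\exp(C(\vth(x,\rho)+\rho))$ and
$\Psi(0)=x$, whose image contains $B(x,\rho^4/L)$. If $\rho_0$ is small, then
$\rho^5<\rho^4/L$. The set $\Psi^{-1}(B(x,\rho^5))$ then lies in the interior of the
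Euclidean ball, so it is open in $\R^n$. This gives the chart.

Letting $\rho\to0$ gives the upper bound in \eqref{sharp}. For the lower bound, take
any $L$-bi-Lipschitz chart around $x$. For small $r$, the image of $B(x,r)$ contains a
Euclidean ball of radius $r/L$, so $\Vol B(x,r)\geq L^{-2n}\omega_nr^n$. Hence
$2n\log L\geq-\log\theta(x)\geq1-\theta(x)$.

When $n=3$, the space $X$ is homeomorphic to a smooth manifold \cite{ST,MT}, and we
have shown that it is a Lipschitz manifold. By the theorem of Sullivan \cite{Su}, see
also \cite{TV}, homeomorphic Lipschitz manifolds without boundary of dimension other
than four are homeomorphic by a locally bi-Lipschitz map. This gives the final
assertion.
\end{proof}

\section{Proofs of Corollaries \ref{stab} and \ref{evg}}

\begin{proof}[Proof of Corollary \ref{stab}]
After a fixed rescaling, apply local existence with $s_0$ larger than the diameter
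plus $4$. This gives a flow on the whole manifold $M$ for a uniform time. As in
Section \ref{moll_sect}, Theorem \ref{main} applies with $\ck=M$. So for uniform
constants $T$ and $L_0$, the original manifold is $L_0$-bi-Lipschitz diffeomorphic to
$(M,g(T))$. The metrics $g(T)$ have uniform bounds on diameter, injectivity radius,
and all derivatives of the curvature. They are therefore precompact in the smooth
Cheeger-Gromov topology, and each is $2$-bi-Lipschitz diffeomorphic to a member of a
fixed finite list. This proves the first assertion.

Now let $f_i:M_i\to X$ be $o(1)$-Gromov-Hausdorff approximations. Every subsequence
has a further subsequence along which there are $2L_0$-bi-Lipschitz diffeomorphisms
$F_i:M_i\to N$ onto one member $N$ of the list. By Arzel\`a-Ascoli, we may also assume
that there is a $2L_0$-bi-Lipschitz homeomorphism $F:X\to N$ with
$\sup d_N(F_i,F\circ f_i)\to0$. Then $F^{-1}\circ F_i$ is a $4L_0^2$-bi-Lipschitz
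homeomorphism at uniform distance $o(1)$ from $f_i$. Since the first subsequence was
arbitrary, such maps exist for all large $i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{evg}]
Fix $x_0\in M$. For every $\lambda>0$, the metric $\lambda^{-2}g$ satisfies the hypotheses
of Lemma \ref{chart} with $\al_0=1$ and $v_0=\theta_0\omega_n$, and it has
$\vth\leq1-\theta$ at all scales. Fix $\rho\leq\rho_0$ and put
$L=\exp(C(1-\theta+\rho))$. Scaling back, we obtain $L$-bi-Lipschitz embeddings of the
Euclidean balls of radius $\lambda\rho^4$ into $M$, sending $0$ to $x_0$, whose images
contain $B_g(x_0,\lambda\rho^4/L)$. As $\lambda\to\infty$, a subsequence converges to an
$L$-bi-Lipschitz map from $\R^n$ onto $M$. A second application of Arzel\`a-Ascoli, as
$\rho\to0$, gives the stated constant.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AC} G. Anderson and B. Chow, \emph{A pinching estimate for solutions of the
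linearized Ricci flow system on 3-manifolds.} Calc. Var. PDE {\bf 23} (2005).

\bibitem{BCW} R. Bamler, E. Cabezas-Rivas and B. Wilking, \emph{The Ricci flow under
almost non-negative curvature conditions.} Invent. Math. {\bf 217} (2019).

\bibitem{BHS} M. Bonk, J. Heinonen and E. Saksman, \emph{Logarithmic potentials,
quasiconformal flows, and $Q$-curvature.} Duke Math. J. {\bf 142} (2008).

\bibitem{BL} M. Bonk and U. Lang, \emph{Bi-Lipschitz parameterization of surfaces.}
Math. Ann. {\bf 327} (2003).

\bibitem{CLL} P.-Y. Chan, L. Lavoyer and M.-C. Lee, \emph{Weak stability of Ricci flow
with almost WPIC1 curvature.} arXiv:2611.16910.

\bibitem{CC96} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and
the almost rigidity of warped products.} Ann. of Math. {\bf 144} (1996).

\bibitem{CC97} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with
Ricci curvature bounded below. I.} J. Differential Geom. {\bf 46} (1997).

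\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed,
kernel estimates for functions of the Laplace operator, and the geometry of complete
Riemannian manifolds.} J. Differential Geom. {\bf 17} (1982).

\bibitem{CJN} J. Cheeger, W. Jiang and A. Naber, \emph{Rectifiability of singular sets
of noncollapsed limit spaces with Ricci curvature bounded below.} Ann. of Math.
{\bf 193} (2021).

\bibitem{CLN} B. Chow, P. Lu and L. Ni, \emph{Hamilton's Ricci flow.} Graduate Studies
in Mathematics {\bf 77}, AMS (2006).

\bibitem{CN} T. H. Colding and A. Naber, \emph{Lower Ricci curvature, branching and the
bilipschitz structure of uniform Reifenberg spaces.} Adv. Math. {\bf 249} (2013).

\bibitem{DL} A. Deruelle and T. Lamm, \emph{Weak stability of Ricci expanders with
positive curvature operator.} arXiv:1601.00325.

\bibitem{DSS} A. Deruelle, F. Schulze and M. Simon, \emph{On the regularity of Ricci
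flows coming out of metric spaces.} J. Eur. Math. Soc. {\bf 24} (2022).

\bibitem{Hochard} R. Hochard, \emph{Short-time existence of the Ricci flow on complete,
non-collapsed 3-manifolds with Ricci curvature bounded from below.} arXiv:1603.08726.

\bibitem{JL} Y. Jiang and N. Li, \emph{Curvature integral, volume ratio, bi-Lipschitz
for spaces with curvature bounded below.} arXiv:2609.29982.

\bibitem{KLP} V. Kapovitch, N. Lebedeva and A. Petrunin, \emph{Lectures on Alexandrov
spaces with curvature bounded below.} arXiv:2607.12842.

\bibitem{Lai} Y. Lai, \emph{Ricci flow under local almost non-negative curvature
conditions.} Adv. Math. {\bf 343} (2019). arXiv:1804.08073.

\bibitem{MT} A. D. McLeod and P. M. Topping, \emph{Global regularity of
three-dimensional Ricci limit spaces.} arXiv:1803.00414.

\bibitem{OAI} OpenAI, \emph{Bi-Lipschitz coordinates at regular points of noncollapsed
RCD spaces.} Preprint, 25 September 2026, \texttt{github.com/openai/math}.

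\bibitem{ST1} M. Simon and P. M. Topping, \emph{Local control on the geometry in 3D
Ricci flow.} J. Differential Geom. {\bf 122} (2022).

\bibitem{ST} M. Simon and P. M. Topping, \emph{Local mollification of Riemannian
metrics using Ricci flow, and Ricci limit spaces.} Geom. Topol. {\bf 25} (2021).
arXiv:1706.09490.

\bibitem{Su} D. Sullivan, \emph{Hyperbolic geometry and homeomorphisms.} In: Geometric
Topology, Academic Press (1979).

\bibitem{TV} P. Tukia and J. V\"ais\"al\"a, \emph{Lipschitz approximation and
quasiconformal extension.} Ann. Acad. Sci. Fenn. Ser. A I Math. {\bf 6} (1981).

\end{thebibliography}
\end{document}
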